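\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\ko}{\mathcal O}
\newcommand{\kc}{\mathcal C}
\newcommand{\kn}{\mathcal N}
\newcommand{\ke}{\mathcal E}
\newcommand{\ka}{\mathcal A}
\newcommand{\kj}{\mathcal J}
\newcommand{\kr}{\mathcal R}
\newcommand{\kx}{\mathcal X}
\newcommand{\fm}{\mathfrak m}
\newcommand{\Ct}{\widetilde C}
\DeclareMathOperator{\cond}{cond}
\DeclareMathOperator{\mult}{mult}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{sub}[lemma]{}

\title{\bf Generic completeness of the characteristic series\\ of singular curves on arbitrary surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

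\begin{document}
\maketitle
\tableofcontents

\section*{Introduction}\addcontentsline{toc}{section}{Introduction}

Let $S$ be a smooth complex projective surface and $L$ a divisor on $S$. The irreducible curves in $|L|$ with prescribed singularities form a locally closed subscheme. It is cut out locally by $\tau^{es}$ or by $\tau$ equations, according as topological or analytic types are fixed \cite{GL}. The classical problem of the completeness of the characteristic series asks when these equations are independent. In that case the family is smooth of the expected dimension, or \emph{T-smooth}.

Two kinds of criteria are known. The linear criteria of Greuel--Karras \cite{GK} and Greuel--Lossen \cite{GL} allow any number of nodes, but need $K_S\cdot C<0$. The quadratic criteria of Greuel--Lossen--Shustin \cite{GLS1,GLS2}, Chiantini--Sernesi \cite{CS}, Flamini \cite{Fl} and Keilen \cite{Ke} extend to surfaces of general type, but they count the nodes. They stop at about $L^2/4$ nodes, which is half of the arithmetic genus $p_a(L)$, and obstructed curves do appear there \cite{CS}. For the other half of the range, Chiantini and Ciliberto \cite{CC} constructed one regular component on a general surface in $\PP^3$, and they found components of excess dimension when the geometric genus is linear in the degree. Whether the general curve of given geometric genus is nodal was settled for the plane in \cite{AC,Za}. The study of this question by Dedieu and Sernesi \cite{DS} leaves out surfaces of general type.

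Here we treat the general member of a family on an arbitrary surface, for all but a vanishing fraction of the possible numbers of nodes. One source of excess dimension has to be set aside: the curves may come from a cover of $S$, for instance an \'etale one. We call a family \emph{primitive} if there is no fixed generically finite cover of degree at least $2$ to which its general member lifts.

The main result is Theorem \ref{main}. For $L=dH$ with $H$ very ample it says the following, with a constant $c$ depending only on $(S,H)$. \emph{If
\[
\delta\le p_a(L)-c\,d^{3/2},
\]
then every primitive component of the variety of irreducible curves in $|L|$ of geometric genus $g=p_a(L)-\delta$ has dimension $\dim|L|-\delta$. Its general member is nodal, and the nodes impose independent conditions.} More generally, \emph{a primitive component of an equisingular or equianalytic family is generically T-smooth if
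\[
g\ge c\sum w_i^2\qquad\text{and}\qquad g\ge c\,\sqrt{\max(1,w_i)}\;d^{3/2}.
\]}
Here $w_i\le 3\mu_i$ are local weights of the singular points which are not nodes. Thus nodes enter only through the genus, and the remaining singularities are bounded quadratically.

Both exponents are optimal. On a product of two curves of genus $2$ there are primitive families of nodal curves of excess dimension with $g\ge d^{3/2}/\sqrt2$, and $w_i^2$ cannot be replaced by a smaller power (\ref{ex}). Primitive components of the Severi variety exist throughout the range (\ref{exist}). A non-primitive one comes from a cover which is almost unramified along the curve, and needs at least $L^2/4-O(1)$ nodes (Proposition \ref{nonprim}). We do not optimize $c$, and we do not decide whether the primitive component is unique.

As in \cite{CS}, an obstruction is viewed as a section of $K_S$ on the normalization of the curve which does not come from $S$ (\S 1). We regard it as a $2$-form on the universal curve. Its exterior derivative defines a rank two bundle with many sections, which must be very unstable (\S 2). It follows that, on a subfamily of small codimension, the form descends to a cover of $S$ (\S 3). The poles of the form or the ramification of the cover then impose more conditions on the subfamily than its codimension permits (\S 4). That badly behaved families of curves should be explained by covers is also the theme of Lehmann--Riedl--Tanimoto \cite{LRT} for Fano varieties; their results are not used here.

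\section{The characteristic series on the normalization}

Throughout, $H$ is a very ample divisor on $S$.

\begin{sub}\label{fam}
A \emph{family} is an irreducible locally closed subvariety $W\subset|L|$ of positive dimension whose general member $C$ is reduced and irreducible. We replace $W$ by dense open subsets whenever convenient. Hence we may assume that $W$ is smooth and that the normalizations $\nu:\Ct\to C$ form a smooth proper family $\kc_W\to W$, with a dominant morphism $F:\kc_W\to S$. We put
\[
f=F|_{\Ct},\qquad g=g(\Ct),\qquad n=H\cdot C,\qquad N=K_{\Ct}\otimes f^*K_S^{-1}.
\]
Write $F=(\xi,\eta)$ in local coordinates, let $t$ be a coordinate along the fibres of $\kc_W$, and denote derivatives by subscripts. A vector $v\in T_CW$ defines
\[
a(v)=\xi_t\eta_v-\eta_t\xi_v\ \in H^0(\Ct,N).
\]
If $G$ is a local equation of the family, then $(G_\xi,G_\eta)=\lambda\cdot(-\eta_t,\xi_t)$ on $\Ct$, where $\lambda$ generates the conductor $\cond(\ko_C)$. Therefore $G_v=-\lambda\,a(v)$. So, under the identification $\nu_*N=\cond(\ko_C)\cdot\ko_C(C)$, the map $a$ is the characteristic map up to sign. In particular it is injective.
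\end{sub}

\begin{sub}\label{marked}
Fix a family $V$ and a set of \emph{marked} singular points of its general member, invariant under monodromy. At a marked point $x$, let $I_x\subset\ko_{C,x}$ be the equisingularity ideal $I^{es}(C,x)$. If $V$ is equianalytic, we may take the Jacobian ideal $j(C,x)$ instead. At all other points let $I_x=\cond(\ko_{C,x})$. These ideals define a subsheaf $\kn'\subset\ko_C(C)$, and $T_CV\subset H^0(\kn')$ (cf.\ \cite[\S\S 1, 3]{GL}).

By \cite[Prop.\ II.2.14]{GLS3}, $I^{es}$ is the direct sum of the plane spanned by the two partial derivatives and the ideal $I^{es}_{\rm fix}\supset\fm_x\,j$ of equisingular deformations along the trivial section. Hence at a marked point there is a surjection
\begin{equation}\label{vel}
I_x/\fm_xI_x\longrightarrow T_xS
\end{equation}
which sends $v\in T_CV$ to the velocity of the singular point.

As in \cite[4.2]{GL}, let $\cond(I_x)$ be the largest ideal of the normalization contained in $I_x$. The \emph{weight} of a marked point is
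\[
w_x=\dim_\C\bigl(\cond(\ko_{C,x})/\cond(I_x)\bigr)+\mult_xC .
\]
Let $P$ be the effective divisor on $\Ct$ supported over the marked points and defined there by $\fm_x\cond(I_x)=\cond(\ko_{C,x})(-P)$. Its degree over $x$ is $w_x$. We have $\nu_*N(-P)\subset\kn'$, and even $\nu_*N(-P)\subset\fm_x\kn'$ at a marked point $x$. After shrinking $V$, the divisors $P$ form a relative divisor on $\kc_V$.
\end{sub}

\begin{sub}\label{inv}
Let $W\subset V$ be a subfamily with general member $C$. It inherits $P$ and $\kn'$ from $V$. A marked point $x$ is \emph{free} in $W$ if $T_CW$ maps onto $T_xS$ under \eqref{vel}. In this case each point of $\Ct$ over $x$ traces a local section of $\kc_W\to W$ on which $F$ is a submersion. We call these points of $\Ct$ free as well. We use the following notation:
\begin{itemize}
\item $Y_W$ is the set of marked points which are not free;
\item $\Gamma_W$ is the base divisor of $a(T_CW)\subset H^0(N)$;
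\item $\Delta_W=\max(\Gamma_W-P,0)$;
\item $Q_W$ is the sum of $\Delta_W$ and the part of $P$ lying over $Y_W$;
\item $\rho_W=\#Y_W+\deg\Delta_W$ and $e_W=\chi(\kn')-\dim W$.
\end{itemize}
Thus $\rho_W$ counts the visible extra conditions satisfied by $W$, and $e_W$ measures its codimension. Away from the free points we have $\Gamma_W\le P+\Delta_W=Q_W$. Put $w=\max(1,w_x)$. The definition and the Cauchy--Schwarz inequality give
\begin{equation}\label{CS}
\deg Q_W\le w\rho_W,\qquad (\deg Q_W)^2\le 2\rho_W\cdot\max\Bigl(\sum w_x^2,\ \deg\Delta_W\Bigr).
\end{equation}
\end{sub}

\begin{lemma}\label{rho}
$\rho_W\le 2e_W+2h^0\bigl(\Ct,f^*K_S(P+\Delta_W)\bigr)$.
\end{lemma}

\begin{proof}
Let $\kn''\subset\kn'$ be the $\ko_C$-submodule generated by $T_CW$ and $\nu_*N(-P-\Delta_W)$, and let $\ell$ be its colength. It is contained in $\nu_*N(-\Gamma_W)$, so its intersection with $\nu_*N(-P)$ is $\nu_*N(-P-\Delta_W)$. Hence $\ell\ge\deg\Delta_W$. By \eqref{vel}, $\kn''\ne\kn'$ at every point of $Y_W$. So $\ell\ge\rho_W/2$. Finally,
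\[
\dim W\le h^0(\kn'')=\chi(\kn')-\ell+h^1(\kn''),
\]
and $h^1(\kn'')\le h^1(N(-P-\Delta_W))=h^0(f^*K_S(P+\Delta_W))$.
\end{proof}

\begin{sub}\label{covers}
A \emph{cover} is a surjective morphism $\pi:X\to S$ from a smooth connected projective surface; degree $1$ is allowed. Its Jacobian divisor is denoted by $R\sim K_X-\pi^*K_S$. A curve \emph{lifts} to $X$ if it is the birational image of a curve on $X$. This depends only on the field $\C(X)$, and the members of a family which lift to a given cover form a constructible set. A family is \emph{primitive} if there is no cover of degree $\ge2$ to which its general member lifts.
\end{sub}

\begin{lemma}\label{ram}
If $F=\pi\circ F_X$ for a cover $\pi$ and a morphism $F_X:\kc_W\to X$, then $F_X^*R|_{\Ct}\le Q_W$.
\end{lemma}

\begin{proof}
Each $a(v)$ is divisible by the Jacobian of $\pi$, so $F_X^*R|_{\Ct}\le\Gamma_W$. At a free point $F$ is a submersion, so the Jacobian does not vanish there.
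\end{proof}

\section{Bundles on curves whose genus is large compared to the degree}

In this section $\Ct$ is a smooth curve of genus $g$, mapped birationally to a projective curve of degree $n\le g$.

\begin{lemma}\label{cast}
Let $A$ be a line bundle on $\Ct$ of degree at most $\mu$, where $\mu\ge0$. Then
\begin{itemize}
\item[(i)] $h^0(A)\le(\mu+n)^2/2g$;
\item[(ii)] $h^0(A)\le(\mu+2n)/3$ if $\mu\le g$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $h^0(A)>0$. The series $|A(1)|$ is birational, of degree at most $D=\mu+n$. Its dimension is $s+1$ with $s\ge h^0(A)$, because $h^0(\ko(1))\ge3$. Castelnuovo's bound \cite[III.2]{ACGH} gives
\[
g\le\sum_{i\ge1}\max(0,D-is)\le D^2/2s,
\]
which proves (i). In (ii) we may assume $3s>D$, so that only $i=1,2$ contribute. If $D<2s$, then $g\le D-s<s\le D-g\le n$, which is excluded. Hence $g\le 2D-3s$, and $3s\le\mu+2n$.
\end{proof}

\begin{lemma}\label{rank2}
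Let $\ke$ be a globally generated bundle of rank $2$ on $\Ct$ with
\[
\deg\ke\le 2g-2+m,\qquad h^0(\ke)\ge g-m,\qquad g\ge 13m+8n+2
\]
for some $m\ge0$. Then there is a line subbundle $\ka\subset\ke$ with $h^0(\ke/\ka)\le 2m+2n$.
\end{lemma}

\begin{proof}
We may assume that $m$ is an integer. Some non-zero section vanishes at $\lfloor(g-m-1)/2\rfloor$ points. It spans a subbundle $\ka$ with $\deg\ka\ge6m+4n$. Put
\[
\mu=\min(\deg\ka,\ \deg\ke/\ka,\ g-1)\ge0 .
\]
For some $i$ with $0\le i\le m$, one of the bundles $\ka$, $\ke/\ka$ has degree $\mu+i$, and the other has degree at most $(2g-2-\mu)+(m-i)$. Lemma \ref{cast}(ii) and Riemann--Roch give
\[
g-m\le h^0(\ka)+h^0(\ke/\ka)\le m+(g-1-\mu)+\tfrac23(\mu+2n).
\]
Hence $\mu<6m+4n$. This forces $\mu=\deg\ke/\ka$, and Lemma \ref{cast}(ii) gives the claim.
\end{proof}

\section{Descent of obstructions to a cover of the surface}

\begin{sub}\label{ass}
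Let $V$ be a family with marked points. In this section we assume, for some $\theta\le10^{-6}$,
\begin{equation}\label{small}
|K_S\cdot C|\le3n,\qquad n\le\theta g,\qquad \sum w_x^2\le\theta g .
\end{equation}
Then $\deg P\le\theta g$ and $\chi(\kn')\ge\chi(N(-P))\ge(1-5\theta)g$. A subfamily $W$ is called \emph{large} if
\[
\dim W\ge(1-34\theta)g\qquad\text{and}\qquad e_W\le n^2/g+\rho_W/10 .
\]
In order to cover irregular surfaces we work with $M=K_S+H$ instead of $K_S$.
\end{sub}

\begin{lemma}\label{large}
If $\dim W\ge(1-34\theta)g$, then $\deg\Gamma_W\le71\theta g$. If $W$ is large, then moreover $\rho_W\le\theta g$ and $\dim W\ge(1-6\theta)g$.
\end{lemma}

\begin{proof}
If $\deg\Gamma_W>71\theta g$, then $\deg N(-\Gamma_W)<2g-2-68\theta g$. Clifford's theorem gives $\dim W\le h^0(N(-\Gamma_W))<(1-34\theta)g$. This proves the first claim.

Let $W$ be large. By Lemma \ref{cast}(i), $h^0(f^*K_S(P+\Delta_W))\le3000\,\theta^2g$. Lemma \ref{rho} now gives $\frac45\rho_W\le6002\,\theta^2g$. Hence $\rho_W\le\theta g$ and $e_W\le\theta g$.
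\end{proof}

\begin{proposition}\label{descent}
Let $W$ be large. Let $\sigma\neq0$ be a rational section of $F^*M$ on $\kc_W$ whose restriction to the general fibre lies in $H^0(f^*M(P+\Delta_W))$ and has the largest polar divisor occurring in this space. Then there is an integer $j\le14\theta g$ such that a dense subset of $W$ is covered by an algebraic system of subfamilies $W'$ with the following properties.
\begin{itemize}
\item[(i)] $W'$ has codimension at most $2j$ in $W$.
\item[(ii)] There are a cover $\pi:X\to S$, a morphism $F_X:\kc_{W'}\to X$ over $S$ and a rational section $\sigma_X$ of $\pi^*M$ such that $\sigma=F_X^*\sigma_X$ on $\kc_{W'}$.
\item[(iii)] Both $j$ and $h^0(f^*M(P+\Delta_W))$ are at most $h^0(f^*M(3Q_{W'}))$.
\end{itemize}
\end{proposition}

\begin{proof}
Shrink $W$ so that the union of the supports of $P$, $\Delta_W$ and ${\rm div}(\sigma)$ is \'etale over $W$. Let $P_\sigma\le P+\Delta_W$ be the polar divisor of $\sigma$ on $\Ct$, and put $T=T_CW$.

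\emph{Step 1: the exterior derivative.} Locally write $\sigma=u\cdot F^*s$, where $s$ generates $M$. For $v,v'\in T$ put
\[
b(v,v')=\det\begin{pmatrix}\xi_t&\eta_t&u_t\\ \xi_v&\eta_v&u_v\\ \xi_{v'}&\eta_{v'}&u_{v'}\end{pmatrix}.
\]
Multiplying $u$ by a function of $(\xi,\eta)$ multiplies $b$ by the same function. Under changes of coordinates $b$ transforms like $a$. So $b(v,v')$ is a rational section of $N\otimes f^*M=K_{\Ct}\otimes f^*H$. Differentiation raises the order of a pole by at most one, so its poles are bounded by $2P_\sigma$.

Now take for $s$ a fixed rational section of $M$, so that $u$ is a rational function on $\kc_W$. At the generic point of $\Ct$, a vector $v\in T$ defines a normal vector
\[
v^\sharp\in(f,u)^*T_{S\times\PP^1}/T_{\Ct}.
\]
Let $\ke$ be the $\ko_{\Ct}$-module generated by these vectors. Since $v^\sharp$ determines $a(v)$, we have $T\subset H^0(\ke)$. Up to a fixed factor, $v^\sharp\wedge v'^\sharp=b(v,v')$.

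If $\ke$ has rank $1$, put $T_0=T$. Otherwise Lemma \ref{large} gives
\[
\deg\ke\le2g-2+n+2\deg P_\sigma\le2g-2+5\theta g,\qquad \dim T\ge g-6\theta g.
\]
So Lemma \ref{rank2} applies with $m=6\theta g$, and we put $T_0=T\cap H^0(\ka)$. In both cases $b$ vanishes on $T_0\times T_0$, and $j:=\dim T/T_0\le14\theta g$.

\emph{Step 2: the subfamily.} If $j=0$, let $W'=W$. Otherwise consider the map induced by $(F,u)$ on the $j$-fold fibre product,
\[
\kc_W\times_W\dots\times_W\kc_W\dashrightarrow(S\times\PP^1)^j .
\]
Let $W'$ be the image in $W$ of a component of a general fibre. At a general point $(C,y_1,\dots,y_j)$ of this component, generic smoothness gives
\[
T_CW'=\{v\in T\mid v^\sharp(y_1)=\dots=v^\sharp(y_j)=0\}.
\]
This proves (i). No non-zero element of the $j$-dimensional space $T/T_0\subset H^0(\ke/\ka)$ vanishes at $j$ general points. Hence $T_CW'\subset T_0$.

So $b$ vanishes on $T_CW'$, which means that $(F,u)$ has rank at most $2$ on $\kc_{W'}$. Since $\dim W'>0$, the map $F$ is dominant. The image of $(F,u)$ is therefore a surface which dominates $S$. Let $X$ be a resolution of its closure. The indeterminacy locus of $\kc_{W'}\dashrightarrow X$ has codimension at least $2$, so it disappears when $W'$ is shrunk. This proves (ii).

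\emph{Step 3: the poles of $\sigma$.} From now on ``free'' refers to $W'$. By (ii), no component of the polar divisor of $\sigma$ on $\kc_{W'}$ dominates $S$. So $P_\sigma$ contains no free point. As $\Delta_W\le\Delta_{W'}$, we get $P_\sigma\le Q_{W'}$. By the maximality of $P_\sigma$,
\[
H^0(f^*M(P+\Delta_W))\subset H^0(f^*M(Q_{W'})).
\]

\emph{Step 4: the variation of $\sigma$.} For $v\in T$ and $0\ne v'\in T_0$ consider the rational section
\[
\sigma_v=b(v,v')/a(v')
\]
of $f^*M$. It does not depend on $v'$, because the vectors $v'^\sharp$ are proportional over $\C(\Ct)$. The map $v\mapsto\sigma_v$ is linear with kernel $T_0$. It remains to show that the poles of $\sigma_v$ are bounded by $3Q_{W'}$.

Let $y\in\Ct$ be a point which is not free. Choose $v'\in T_CW'$ such that $a(v')$ has minimal order at $y$. Then the pole of $\sigma_v$ at $y$ is bounded by $2P_\sigma+\Gamma_{W'}\le3Q_{W'}$.

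Let $y$ be free, and compute with a local generator $s$. By Step 3, $u$ is holomorphic near $y$ on $\kc_W$. On $\kc_{W'}$ the map $F$ is a submersion at $y$ and $(F,u)$ has rank $2$. Hence $du=\alpha\,d\xi+\beta\,d\eta$ there, with $\alpha,\beta$ holomorphic. Take $v'\in T_CW'$. A column operation in the determinant gives $\sigma_v=\pm(u_v-\alpha\xi_v-\beta\eta_v)$, which is holomorphic at $y$.
\end{proof}

\section{Completeness of the characteristic series}

We first show that descent forces $Q_{W'}$ to be big. There are two cases, according to the degree of the cover.

\begin{lemma}\label{polar}
Assume that $L-\varepsilon nH$ is nef. Let $W$ be a subfamily, and let $\sigma$ be a rational section of $M$ on $S$ which is not regular. If the poles of $f^*\sigma$ are bounded by $Q_W$ for general $C\in W$, then $\deg Q_W\ge\varepsilon n/2$.
\end{lemma}

\begin{proof}
Blow up, one after the other, points common to the strict transforms of all general members of $W$. Each step lowers their self-intersection, which stays non-negative. So we arrive at $\pi:S'\to S$ such that the general strict transform $C'$ avoids any given finite set. Let $m_i$ be the multiplicities of the strict transforms of $C$ at the centres. By Lemma \ref{ram},
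\[
\sum m_i=R\cdot C'\le\deg Q_W .
\]
Let $\Pi$ be a component of the polar divisor of $\sigma$, and $\Pi'$ its strict transform. The curve $C'$ meets $\Pi'$ away from the other components of ${\rm div}(\pi^*\sigma)$. Hence $\Pi'\cdot C'\le\deg Q_W$. All multiplicities of $\Pi$ and of its strict transforms are at most $H\cdot\Pi$. Therefore
\[
\varepsilon n\,(H\cdot\Pi)\le\Pi\cdot C\le\Pi'\cdot C'+(H\cdot\Pi)\sum m_i\le2\,(H\cdot\Pi)\deg Q_W. \qedhere
\]
\end{proof}

The next proof differentiates sections in the direction of a parameter, a device familiar from \cite{EKL}.

\begin{lemma}\label{moving}
There is a countable set $\mathfrak F$ of finite extensions of $\C(S)$ with the following property. If $\pi:X\to S$ is a cover with $\C(X)\notin\mathfrak F$, and $D$ is a nef divisor on $X$ with $D^2>0$, then
\[
2\,(R\cdot D)(\pi^*H\cdot D)\ge D^2 .
\]
\end{lemma}

\begin{proof}
By the theory of Hilbert schemes, all covers occur in countably many smooth projective families $\Phi:\kx\to S\times B$, with $B$ smooth, affine and irreducible. By Noetherian induction it suffices to treat the general member of such a family. Let $\kr$ be the Jacobian divisor of $\Phi$.

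Suppose that no component of $\kr$ is mapped onto a divisor dominating both $S$ and $B$. Then the general members, taken as finite normal covers, are branched within a fixed curve of $S$, by purity of the branch locus. The fundamental group of the complement is finitely generated. So only finitely many fields occur, and we put them into $\mathfrak F$.

Otherwise let $\kr_1$ be such a component, with ramification index $e\ge2$. Choose a vector field $\partial$ on $B$ such that $(0,\partial)$ is not tangent to $\Phi(\kr_1)$. It lifts to a rational vector field $\nabla$ on $\kx$ with poles bounded by $\kr$. Since $\nabla$ kills functions from $S$, it acts on rational sections of the pull-back of $\ko_S(lH)$. This bundle comes from an ample bundle on the Stein factorization of $\Phi$. So, for some $l$, it has a section $\varphi$ vanishing to order exactly $1$ along $\kr_1$.

The poles of $\nabla^i\varphi$ are bounded by $2i\kr$. Near a general point of $\kr_1$, choose a coordinate $z$ such that $z^e$ is the pull-back of an equation of $\Phi(\kr_1)$, and pull the other coordinates back from $S\times B$. Then $\nabla z=z^{1-e}\cdot{\rm unit}$. By induction, $\nabla^i\varphi=z^{1-ie}\cdot{\rm unit}$ for all $i$.

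Let $Z_i$ be the polar divisor of $\nabla^i\varphi$ on a general fibre $X$. We obtain
\[
0\le Z_i\le2iR,\qquad \pi^*H\cdot Z_i\ge2i-1,\qquad Z_i\cdot(Z_i+l\pi^*H)\ge0 .
\]
The last inequality holds because zeros and poles have no common component. A limit point $Z$ of the divisors $Z_i/i$ thus satisfies
\[
0\le Z\le2R,\qquad \pi^*H\cdot Z\ge2,\qquad Z^2\ge0 .
\]
Decompose $Z$ and $\pi^*H$ along $D$ and the negative definite space $D^\perp$. The Cauchy--Schwarz inequality gives $D^2(Z\cdot\pi^*H)\le2(Z\cdot D)(\pi^*H\cdot D)$, and the lemma follows.
\end{proof}

Let $H_S^{es}$ and $H_S^{ea}$ be the equisingular and the equianalytic Hilbert scheme of \cite{GL}. Let $\kj^{es},\kj^{ea}\subset\ko_S$ be the ideal sheaves given by the ideals $I^{es}(C,x)$ and $j(C,x)$. Their colengths are $\tau^{es}(C)$ and $\tau(C)$.

\begin{theorem}\label{main}
Let $S$ be a smooth complex projective surface, $H$ a very ample divisor and $\varepsilon>0$. There is a constant $c=c(S,H,\varepsilon)$ such that the following holds for every divisor $L$ of degree $n=H\cdot L$ for which $L-\varepsilon nH$ is nef.
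\begin{itemize}
\item[(i)] Let $V$ be a primitive irreducible component of the variety of reduced irreducible curves in $|L|$ of geometric genus $g=p_a(L)-\delta$. If
\[
g\ge c\,n^{3/2},
\]
then $\dim V=\dim|L|-\delta$. The general member of $V$ has only nodes, and they impose independent conditions on $|L|$.
\item[(ii)] Let $V$ be a primitive irreducible component of $H^{es}_S\cap|L|$ (respectively $H^{ea}_S\cap|L|$) whose general member $C$ is irreducible of geometric genus $g$. Let $w_1,\dots,w_r$ be the weights of the singular points which are not nodes, and $w=\max(1,w_1,\dots,w_r)$. If
\[
g\ge c\sum_{i=1}^rw_i^2\qquad\text{and}\qquad g\ge c\sqrt w\;n^{3/2},
\]
then $H^1(S,\kj^{es}(L))=0$ (respectively $H^1(S,\kj^{ea}(L))=0$). In particular the scheme is smooth at $C$ of dimension $\dim|L|-\tau^{es}(C)$ (respectively $\dim|L|-\tau(C)$).
\end{itemize}
\end{theorem}

\begin{sub}\label{const}
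{\bf Choice of constants.} Replacing $H$ by a multiple changes $n$ and $\varepsilon$ only by constant factors. So we may assume that $3H\pm K_S$ are nef, that $H^2\ge h^1(\ko_S)+3$ and that $\varepsilon\le1$. Put $\theta=10^{-6}\varepsilon^2$ and take $c\ge1/\theta$. The inequalities in (ii) then imply \eqref{small} and
\begin{equation}\label{three}
w\,n^3\le\theta g^2 .
\end{equation}
Since $g\le n^2$, they also imply $n\ge c^2$. Enlarging $c$, we may therefore assume that $n>H\cdot M$ and that $L-K_S$ is ample. Then $H^i(\ko_S(L))=0$ for $i>0$. The Hodge index theorem gives $2g-2\le n^2/H^2+3n$, whence
\begin{equation}\label{irr}
n^2/g\ge H^2\ge h^1(\ko_S)+3 .
\end{equation}

Call a family \emph{admissible} if its very general member lifts to no cover of degree $\ge2$ with field in $\mathfrak F$. Since $\mathfrak F$ is countable, primitive families are admissible. For the same reason, if a dense subset of an admissible family is covered by an algebraic system of subfamilies, then a very general one of them is admissible.
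\end{sub}

\begin{proposition}\label{key}
In the situation of \ref{const}, let $V$ be an admissible family whose marked points satisfy the two inequalities of Theorem \ref{main}(ii). Assume $e_V\le n^2/g$. Let $C\in V$ be general and put $E=P+\Delta_V$.
\begin{itemize}
\item[(i)] The restriction $H^0(S,M)\to H^0(\Ct,f^*M(E))$ is surjective.
\item[(ii)] Let $\kj\supset\ko_S(-C)$ be the ideal sheaf with $\kj(L)/\ko_S=\nu_*N(-E)$. Then $H^1(S,\kj(L))=0$.
\end{itemize}
\end{proposition}

\begin{proof}
(i) By \ref{ass}, $V$ is large. Suppose that (i) fails. Among all large admissible subfamilies $W$ for which
\[
H^0(S,M)\to H^0(f^*M(P+\Delta_W))
\]
is not surjective, choose one with $\rho=\rho_W$ maximal. The target spaces form a vector bundle over a dense open subset of $W$. Choose a rational section $\sigma$ of it which has maximal poles and does not lie in the image of $H^0(S,M)$. Apply Proposition \ref{descent}, and take $W'$ very general. Then $W'$ is admissible, and surjectivity fails for $W'$ as well, since $\Delta_{W'}\ge\Delta_W$. We show that $W'$ is large and that $\rho'=\rho_{W'}$ exceeds $\rho$, which is a contradiction.

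By Lemma \ref{large}, $\dim W'\ge(1-6\theta)g-2j\ge(1-34\theta)g$, and so $\deg\Delta_{W'}\le71\theta g$. Put $q=\deg Q_{W'}$. Then $q\le72\theta g$, and \eqref{CS} gives
\begin{equation}\label{q}
q^2\le142\,\theta g\rho' .
\end{equation}
We claim that
\begin{equation}\label{lower}
n^2/g\le6\cdot10^{-4}\rho' .
\end{equation}
Let $\pi:X\to S$ be the cover of Proposition \ref{descent}(ii).

If $\deg\pi=1$, then $\sigma_X$ is a rational section of $M$ on $S$. It is not regular, by the choice of $\sigma$. Its poles on $\Ct$ are bounded by $Q_{W'}$, by Step 3 above. Lemma \ref{polar} gives $n\le2q/\varepsilon$, and \eqref{lower} follows from \eqref{q}.

If $\deg\pi\ge2$, then $\C(X)\notin\mathfrak F$, because $W'$ is admissible. The curve $D=F_X(\Ct)$ moves, so it is nef. Lemma \ref{ram} gives $R\cdot D\le q$, and adjunction gives
\[
D^2\ge2g-2-K_S\cdot C-R\cdot D\ge g .
\]
By Lemma \ref{moving}, $q\ge g/2n$. Using \eqref{CS} and \eqref{three} we get $\rho'\ge g/2nw\ge n^2/2\theta g$. This proves \eqref{lower}.

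Now Lemma \ref{cast}(i), together with \eqref{q} and \eqref{lower}, yields
\[
h^0(f^*M(3Q_{W'}))\le\frac{(5n+3q)^2}{2g}\le\frac{25n^2+9q^2}{g}\le\frac{\rho'}{50}.
\]
By Proposition \ref{descent}(iii), both $j$ and $h^0(f^*K_S(P+\Delta_W))$ are at most $\rho'/50$. Since $W$ is large, Lemma \ref{rho} gives
\[
\rho\le2n^2/g+\rho/5+\rho'/25 .
\]
Hence $\rho\le\rho'/10$, and $\rho'>0$ by \eqref{lower}. Finally,
\[
e_{W'}\le e_W+2j\le n^2/g+\rho'/100+\rho'/25\le n^2/g+\rho'/10 .
\]
So $W'$ is large, and (i) is proved.

(ii) Consider the sequence $0\to\ko_S\to\kj(L)\to\nu_*N(-E)\to0$. Its connecting maps are Serre dual to the restrictions
\[
r^i:H^i(S,K_S)\to H^i(\Ct,f^*K_S(E)),\qquad i=0,1.
\]
So we have to show that $r^0$ is surjective and $r^1$ is injective. A general curve $B\in|H|$ gives a commutative diagram with exact rows
\[
\begin{array}{ccccccccccc}
0&\to&H^0(K_S)&\to&H^0(M)&\to&H^0(K_B)&\to&H^1(K_S)&\to&0\\
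&&\downarrow&&\downarrow&&\downarrow&&\downarrow\\
0&\to&H^0(f^*K_S(E))&\to&H^0(f^*M(E))&\to&\C^n&\to&H^1(f^*K_S(E)).
\end{array}
\]
The second vertical map is surjective by (i). The third is evaluation at the $n$ points of $B\cap C$, and it is injective because $n>H\cdot M=\deg K_B$. A diagram chase finishes the proof.
\end{proof}

\begin{sub}
{\bf Proof of Theorem \ref{main}.} (ii) Mark the singular points which are not nodes. At a node, $I^{es}$, $j$ and the conductor coincide. So $\kn'$ has colength $\tau'=\tau^{es}(C)$ (respectively $\tau(C)$) in $\ko_C(C)$. Locally our scheme is the preimage of a smooth germ of codimension $\tau'$ in the product of the semiuniversal base spaces \cite[1.4, 2.7]{GL}. Hence $\dim V\ge\dim|L|-\tau'$. As $\chi(\kn')=h^0(L)-\chi(\ko_S)-\tau'$, we get
\[
e_V\le1-\chi(\ko_S)\le h^1(\ko_S).
\]
By \eqref{irr}, Proposition \ref{key} applies. The ideal $\kj$ has finite colength in $\kj^{es}$ (respectively $\kj^{ea}$), and the vanishing follows. The Zariski tangent space at $C$ then has dimension $\dim|L|-\tau'$, which proves smoothness.

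(i) Mark no point, so that $P=0$ and $\kn'=\nu_*N$ has colength $\delta$. The $\delta$-constant stratum of a plane curve singularity has codimension equal to its $\delta$-invariant \cite{DH}. Hence $\dim V\ge\dim|L|-\delta$, and $e_V\le h^1(\ko_S)$ as before.

Let $V_1\subset V$ be an admissible subfamily of codimension $k\le3$. By \eqref{irr}, Proposition \ref{key} applies to $V_1$ and gives
\begin{equation}\label{count}
\dim|L|-\delta-k\le\dim V_1\le h^0(\kj(L))-1=\dim|L|-\delta-\deg\Gamma_{V_1}.
\end{equation}
For $V_1=V$ we obtain the dimension of $V$, the independence of the adjoint conditions, and $\Gamma_V=0$. Since every $a(v)$ vanishes at the ramification points of $f$, all branches of $C$ are smooth.

Suppose that the general member has a point with three or more branches. Fixing a very general position of this point gives an admissible $V_1$ with $k\le2$ and $\deg\Gamma_{V_1}\ge3$. Suppose that it has two tangent branches. Fixing the point and the tangent direction gives $k\le3$ and $\deg\Gamma_{V_1}\ge4$. Both cases contradict \eqref{count}. So $C$ is nodal. \qed
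\end{sub}

\section{Applications and Examples}

\begin{sub}
{\bf Weights.} From the parametrizations one finds $w=k+1$ for a singularity $A_k$ with $k\ge2$. For the topological type of an ordinary $m$-fold point with $m\ge3$ one finds $w=2m$. In general, $\cond(I_x)$ contains the product of $\cond(\ko_{C,x})$ with a generic polar. The polar meets $C$ with multiplicity $\mu+m-1$, where $m=\mult_xC$. Hence $w\le\mu+2m-1\le3\mu$ for every singularity which is not a node.
\end{sub}

\begin{corollary}
Fix $S$, $H$ and a bound $\mu_0$. There is a constant $c$ with the following property. Let $C$ be a general member of a primitive component of $H_S^{ea}\cap|dH|$. Assume that $C$ is irreducible, with any number of nodes and $k$ further singular points of Milnor number at most $\mu_0$. If
\[
g(\Ct)\ge c\,(k+d^{3/2}),
\]
then $|dH|$ induces a joint versal deformation of all singular points of $C$. In particular they can be deformed independently of each other.
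\end{corollary}

\begin{proof}
By Theorem \ref{main}(ii), $H^0(\ko_S(dH))$ maps onto the direct sum of the Tjurina algebras.
\end{proof}

\begin{sub}\label{exist}
{\bf Existence of primitive components.} Primitivity can be checked with two observations.
\begin{itemize}
\item If the general member of $V$ lifts to a cover, then so does every component of multiplicity one of a curve in $\overline V$. Indeed, the lifts have bounded degree on the finite normal model of the cover, and we may pass to a limit cycle.
\item By Bertini's irreducibility theorem, the general member of a base point free linear system with two-dimensional image does not lift to a given cover of degree $\ge2$.
\end{itemize}

Fix $a$ such that $aH-K_S-2H$ is nef, and let $A\in|aH|$ be general. Let $D$ be a union of $d-a$ general members of $|H|$. The adjoint sequence of $D$ and Kodaira vanishing show that the nodes of $D$, together with any one point of $A\cap D$, impose independent conditions on $|dH|$. So we can keep any $\delta$ nodes of $D$ and smooth all other nodes of $A+D$. The resulting curves are irreducible, and their family is primitive by the two observations. Thus primitive components exist for all
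\[
\delta\le\tbinom{d-a}{2}H^2=p_a(dH)-O(d).
\]
\end{sub}

The components excluded from Theorem \ref{main}(i) are subject to strong restrictions.

\begin{proposition}\label{nonprim}
With the conventions of \ref{const}, let $V$ be a component of the variety of irreducible curves of genus $g\ge c\,n^{3/2}$ in $|L|$. Assume that its general member is the birational image of a curve $D$ on a fixed cover $\pi:X\to S$ of degree $k\ge2$. Then
\[
R\cdot D\le35\,\frac{n^2}{g},\qquad \delta\ge\Bigl(1-\frac1k\Bigr)\frac{L^2}{2}-18\,\frac{n^2}{g}.
\]
In particular all components are primitive if $\delta\le L^2/4-c'$, for a constant $c'=c'(S,H,\varepsilon)$.
\end{proposition}

\begin{proof}
Mark no point. As before, $e_V\le n^2/g$ and $V$ is large. Near a general point of $V$ the lifts vary holomorphically, so $R\cdot D\le\deg\Gamma_V=\rho_V$ as in Lemma \ref{ram}. Lemmas \ref{rho}, \ref{cast} and \ref{large} give $\rho_V\le34n^2/g+2\theta\rho_V$. This proves the first inequality. The second follows from $2g-2\le D^2+K_S\cdot L+R\cdot D$ and the Hodge index inequality $D^2\le L^2/k$. If $\delta\le L^2/4$, then $n^2/g$ is bounded, because $L^2\ge\varepsilon n^2$.
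\end{proof}

\begin{sub}\label{ex}
{\bf Examples.}

(a) \emph{Primitivity cannot be omitted.} Let $\pi:X\to S$ be a connected \'etale double cover and $L=2mH$ with $m\gg0$. The general member of $|\pi^*mH|$ maps birationally to a curve in $|L|$ with $\delta=L^2/4$ nodes. By Riemann--Roch, these curves form a family of dimension $\dim|L|-\delta+\chi(\ko_S)$. This is too large whenever $\chi(\ko_S)>0$.

\medskip
(b) \emph{The exponent $3/2$ is optimal.} Let $B$ be a curve of genus $2$ and $S=B\times B$. Take a prime $k\ge11$ and put $\beta=k-1$ and $d=k\beta$. Fix line bundles $A$ and $A_2$ on $B$ of degrees $d$ and $\beta$, and let $L=A\boxtimes A_2^{\otimes k}$. Numerically, $L$ is $d$ times a fixed ample class.

Let $\varphi:B'\to B$ be a connected cover of degree $k$ with two simple branch points. Such covers exist for every position of the branch points: send one standard generator of the fundamental group to a $k$-cycle, the other three to $1$, and both small loops to the same transposition. The genus of $B'$ is $k+2$. The line bundles $A_1$ on $B'$ with norm $A$ depend on $k$ parameters. On $X=B'\times B$ take a general curve $D\in|A_1\boxtimes A_2|$, and let $C\in|L|$ be its image.

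The bundle $A_1\boxtimes A_2$ separates subschemes of length $4$, since both factors do. A count of parameters shows that $D\to C$ is a birational immersion without triple points or tangent branches. So $C$ is nodal, and adjunction gives
\[
g=d\beta+2d+\beta+1>d^{3/2}/\sqrt2 .
\]
We have $\dim|L|=d^2-2d$ and $p_a(L)=(d+1)^2$. Hence
\[
\dim|L|-\delta=d\beta-2d+\beta .
\]
On the other hand, already for fixed $\varphi$ the curves $C$ form a family of dimension
\[
k+(d-k-1)(\beta-1)-1=d\beta-2d+\beta+2 .
\]

Let $V$ be a component of the Severi variety which contains an irreducible family of such curves with varying branch points. Suppose that its general member lifts to a fixed cover $X_0$ of degree $\ge2$. Then $D$ lifts to a component of $X\times_SX_0$. By the observations in \ref{exist}, some such component has degree one over $X$. So $\C(X_0)\subset\C(X)$, and equality holds because $k$ is prime. This is impossible, since the branch curve of $X$ moves. Thus $V$ is primitive and has excess dimension.

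\medskip
(c) \emph{The squares of the weights are needed.} Let $k\ge16$ be divisible by $8$, and put $a=k(k-1)/8$. Consider the plane curves of degree $2a$ with equation
\[
F^2=Q\,\ell^{2k}G^2,
\]
where $F,G,Q,\ell$ are general forms of degrees $a$, $a-k-1$, $2$, $1$. Such a curve is the birational image of the smooth curve $F=z\ell^kG$ on the quadric $z^2=Q$, so $g=(a-1)^2$. It has $a(a-k-1)$ nodes and $a$ points of type $A_{2k-1}$. By the genus formula it has no other singularities.

The expected dimension is $a^2-ak+5a$. For fixed $Q$ and $\ell$ the curves already depend on
\[
\tbinom{a+2}{2}+\tbinom{a-k+1}{2}-1=a^2-ak+6a
\]
parameters. Since the conic $Q$ varies, a component containing all these curves is primitive, as in (b). For $k\to\infty$ we have $\sqrt w\,n^{3/2}=o(g)$, and $\sum w_i^s=a(2k)^s=o(g)$ for every $s<2$. So Theorem \ref{main}(ii) becomes false if $w_i^2$ is replaced by $w_i^s$ with $s<2$.
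\end{sub}

\begin{sub}
{\bf Problem.} Is there only one primitive component in the range of Theorem \ref{main}(i)? This would extend Harris's irreducibility theorem to all surfaces in that range. It is close to the question in \cite{CC} whether a Severi variety of a general surface in $\PP^3$ has only one regular component.
\end{sub}

\begin{thebibliography}{ACGH}
\bibitem[AC]{AC} E.~Arbarello, M.~Cornalba: Su una congettura di Petri. Comment. Math. Helv. 56 (1981).
\bibitem[ACGH]{ACGH} E.~Arbarello, M.~Cornalba, P.~Griffiths, J.~Harris: Geometry of Algebraic Curves I. Springer, 1985.
\bibitem[CC]{CC} L.~Chiantini, C.~Ciliberto: On the Severi varieties of surfaces in $\PP^3$. J. Algebraic Geom. 8 (1999).
\bibitem[CS]{CS} L.~Chiantini, E.~Sernesi: Nodal curves on surfaces of general type. Math. Ann. 307 (1997).
\bibitem[DH]{DH} S.~Diaz, J.~Harris: Ideals associated to deformations of singular plane curves. Trans. Amer. Math. Soc. 309 (1988).
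\bibitem[DS]{DS} T.~Dedieu, E.~Sernesi: Equigeneric and equisingular families of curves on surfaces. Publ. Mat. 61 (2017).
\bibitem[EKL]{EKL} L.~Ein, O.~K\"uchle, R.~Lazarsfeld: Local positivity of ample line bundles. J. Differential Geom. 42 (1995).
\bibitem[Fl]{Fl} F.~Flamini: Some results of regularity for Severi varieties of projective surfaces. arXiv:math/0004130.
\bibitem[GK]{GK} G.-M.~Greuel, U.~Karras: Families of varieties with prescribed singularities. Compositio Math. 69 (1989).
\bibitem[GL]{GL} G.-M.~Greuel, C.~Lossen: Equianalytic and equisingular families of curves on surfaces. Manuscripta Math. 91 (1996). Numbering as in the arXiv version of March 1995.
\bibitem[GLS1]{GLS1} G.-M.~Greuel, C.~Lossen, E.~Shustin: Castelnuovo function, zero-dimensional schemes and singular plane curves. J. Algebraic Geom. 9 (2000).
\bibitem[GLS2]{GLS2} G.-M.~Greuel, C.~Lossen, E.~Shustin: Equisingular families of projective curves. arXiv:math/0612310.
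\bibitem[GLS3]{GLS3} G.-M.~Greuel, C.~Lossen, E.~Shustin: Introduction to Singularities and Deformations. Springer, 2007.
\bibitem[Ke]{Ke} T.~Keilen: Smoothness of equisingular families of curves. Trans. Amer. Math. Soc. 357 (2005).
\bibitem[LRT]{LRT} B.~Lehmann, E.~Riedl, S.~Tanimoto: Non-free curves on Fano varieties. arXiv:2304.05438.
\bibitem[Za]{Za} O.~Zariski: Dimension-theoretic characterization of maximal irreducible algebraic systems of plane nodal curves of a given order $n$ and with a given number $d$ of nodes. Amer. J. Math. 104 (1982).
\end{thebibliography}

\end{document}
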